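\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{Var}

\title{The variance of the number of nodal domains of the random monochromatic plane wave is $O(R^2\log R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The \textbf{random monochromatic plane wave} is the smooth centred Gaussian function $f$ on $\R^2$ such that $\E[f(x)f(y)]=J_0(|x-y|)$. We write $N(R,f)$ for the number of its nodal domains lying in the disc $B(0,R)$.

By the work of Nazarov and Sodin \cite{NS09,NS16}, $\E N(R,f)\sim\nu_{BS}R^2/4$ with $\nu_{BS}>0$, and Ingremeau and Rivera \cite{IR} bounded $\nu_{BS}$ from below by counting small domains. For the mean, large domains are a minor correction. For the fluctuations they are the main obstacle. The percolation heuristics of Bogomolny and Schmit \cite{BS} predict a variance of the order of the area. Nazarov and Sodin \cite{NS20} state this prediction, for spherical harmonics of degree $n$, as $n^{2-\eps}<\var<n^{2+\eps}$, and prove a lower bound by a small power of $n$. As for upper bounds, exponential concentration gives $n^{4-2/15}$ on the sphere \cite{NS09} and $R^{4-1/8}$ in the plane (Priya \cite{Pr}). Beliaev, McAuley and Muirhead \cite{BMM23} improved the latter to $R^{7/2}$. We prove the upper bound with the predicted exponent.

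\begin{theorem}\label{t.main}
There is a constant $\kappa\in[0,\infty)$ such that
\[
\var N(R,f)=(\kappa+o(1))\,R^2\log R\qquad\text{as }R\to\infty .
\]
\end{theorem}

The order $R^2\log R$ is that of the variance of the nodal length \cite{Be,NPR}. It is specific to the level zero: at many other levels, the number of components has variance at least $cR^3$ \cite{BMM22}. We expect that $\kappa>0$, but we do not prove this, nor any other lower bound.

Along the way we obtain an estimate on long nodal lines. Let $K(r)$ be the number of components of $f^{-1}(0)\cap\{r\le|x|\le2r\}$ that meet both boundary circles. The Kac--Rice formula only gives $\E K(r)=O(r)$.

\begin{theorem}\label{t.cross}
For all $\eps,A>0$, we have $\prob[K(r)\ge r^{3/4+\eps}]=O(r^{-A})$.
\end{theorem}

Distant regions of the wave are correlated through the narrow beams that join them, so we must show that the number of long nodal curves responds weakly to each beam. We cut the plane into strips and give each strip to a player. The players can follow a curve by exchanging one short message whenever it changes strip. By Theorem~\ref{t.cross} there are few messages, while there are many beams, so little is revealed about each beam.

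The information-theoretic tools come from \cite{BJKS,Ja,BGMNW,HLPS}. The use of planar cuts to limit communication goes back at least to \cite{INW}, and the conclusion is akin to the revealment bound of \cite{SS}. Chaos expansions were applied to cluster counts in \cite{MM}, and the cancellation of the second chaos is the one discovered by Berry \cite{Be}. The proof of Theorem~\ref{t.cross} combines stability with Gaussian concentration, as in \cite{NS09}.

We shall use the following standard facts.
\begin{itemize}
\item \emph{Stability} (see \cite{NS09,NS16}). There is $c>0$ such that, outside an event of probability $Cr^2\tau^c$, any $C^1$ perturbation of $f$ of size $\tau$ on $B(0,r+1)$ moves the nodal set in $B(0,r)$ by an isotopy of size at most $\tau^c$. The isotopy can be chosen to preserve the cells of a given unit grid.

\item \emph{Wave packets.} Let $e_\theta=(\cos\theta,\sin\theta)$, $e_\theta^\perp=e_{\theta+\pi/2}$ and
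\[
u_m[\chi](x)=\frac1{2\pi}\int_{-\pi}^{\pi}\chi(\theta)e^{ix\cdot e_\theta-im\theta}d\theta .
\]
Fix a smooth $\chi_*\geq0$, equal to $1$ on $[-1,1]$, with $\chi_*^2(\theta)+\chi_*^2(\theta+\pi)=1$. Then $f=2\,\mathrm{Re}\sum_{m\in\Z}\xi_mu_m[\chi_*]$, where the $\xi_m$ are independent standard complex Gaussians. If $|\chi^{(k)}|\le C_k\alpha^{-k}$ for all $k$, where $\alpha\le1$, and $|x\cdot e_\theta^\perp-m|\ge w$ on the support of $\chi$, then integration by parts gives
\begin{equation}\label{e.nsp}
|u_m[\chi](x)|\le C_A\big(\max(\alpha^{-1},|x|^{1/2})/w\big)^A\quad\text{for all }A.
\end{equation}
If $\chi$ is a bump function on whose support $|x\cdot e_\theta|\ge|x|/2$, then van der Corput's lemma gives
\begin{equation}\label{e.vdc}
|u_m[\chi](x)|\le C|x|^{-1/2}.
\end{equation}

\item \emph{Gaussian analysis} (see \cite{Jan}). We identify $\ell^2(\Z)$ with $L^2(d\theta/2\pi)$ through the basis $e^{-im\theta}$, so that functions of $\theta$ act on $\xi$ by convolution. For a contraction $T$, put $\Gamma(T)G(\xi)=\E_\zeta G(T\xi+\zeta)$, where $\zeta$ is Gaussian with covariance $1-TT^*$. This operator acts on the $q$th Wiener chaos as $(T^*)^{\otimes q}$. The translation $\tau_x$ acts by $G\circ\tau_x=\Gamma(e^{ix\cdot e_\theta})G$. Hypercontractivity states that $\|\Gamma(T)G\|_p\le\|G\|_{1+(p-1)\|T\|^2}$. Finally, let $E_k$ be events determined by subspaces of a Gaussian Hilbert space whose orthogonal projections satisfy $\sum P_k\le\Lambda$. The Brascamp--Lieb inequality \cite{CDP} gives
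\begin{equation}\label{e.bl}
\prob\Big[\bigcap_k E_k\Big]\le\prod_k\prob[E_k]^{1/\Lambda}.
\end{equation}
\end{itemize}

\paragraph{Notation.} Let $L$ be the large parameter ($r$ in Section~\ref{s.cross}). A quantity is \emph{negligible} if it is $O(L^{-A})$ for every $A$; for a random variable this refers to every $L^p$ norm, $p<\infty$. An event holds \emph{w.o.p.} if its complement has negligible probability. We write $X\prec Y$ if, for every $\gamma>0$, $|X|\le L^\gamma Y$ w.o.p. Such bounds are always uniform in auxiliary parameters. When $X$ has polynomially bounded moments and $Y\ge L^{-C}$ is deterministic, $X\prec Y$ means $\|X\|_p=O(L^\gamma Y)$ for all $p,\gamma$. It is then preserved by averages and conditional expectations.

\section{Proof of Theorem \ref{t.cross}}\label{s.cross}

The idea is that a small perturbation changes the nodal picture in only $r^{3/2}$ places, whereas $k^2$ changes are needed to turn $k$ parallel curves through a right angle.

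Fix a unit square grid. A function is \emph{regular} on a cell if its zero set there is non-singular, is transverse to the sides and avoids the corners. Its \emph{type} is then the class of this zero set under homeomorphisms of the cell fixing the corners.

\begin{lemma}\label{l.hamming}
Let $D$ be a union of cells of diameter at most $r$, and let $\mathrm{dist}(g,g')$ be the number of cells of $D$ on which $g$ and $g'$ have different types. If $\prob[f\in\mathcal A]\ge r^{-A}$ for a fixed $A$, then $\min_{g\in\mathcal A}\mathrm{dist}(f,g)\prec r^{3/2}$.
\end{lemma}

\begin{proof}
Let $k=\lceil\log^2r\rceil$, and let $p_c$ be the Taylor polynomial of $f$ of degree $k$ at the centre $x_c$ of the cell $c$. By stability, w.o.p. $p_c$ and $f$ have the same type on $c$ for all $c$. We remove from $\mathcal A$ the functions for which this fails. Let $\Phi$ be the least number of cells on which the types of the $p_c$ differ from those of some $g\in\mathcal A$. It suffices to prove $\Phi\prec r^{3/2}$.

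View $f$ as the Fourier transform of Hermitian white noise on the circle. Then $p_c$ depends only on the projection $P_c$ of the noise onto the span of the $e^{im\theta-ix_c\cdot e_\theta}$, $|m|\le k$. The classical bound $\sum_c|\int ge^{ix_c\cdot e_\theta}d\theta|^2\le Cr\|g\|_2^2$ gives $\sum_cP_c\le Ckr$. Hence
\[
\sum_c\|P_ch\|\le Ck^{1/2}r^{3/2}\|h\| .
\]
On a line $p+tp'$ of polynomials, the irregular values of $t$ form the projection of a set in $\R^3$ defined by a bounded number of polynomial conditions of degree at most $k+1$. This set has $O(k^C)$ components \cite{Mi}. Since $p_c$ is almost surely regular, almost every line of a given direction contains only $O(k^C)$ irregular points. Therefore, under any translate of the Gaussian measure of covariance $\alpha^2\,\mathrm{Id}$, a shift by $h$ changes the type of $p_c$ with probability at most $Ck^C\|P_ch\|/\alpha$.

Realise the relevant finite-dimensional Gaussian vector as the endpoint $B_1$ of a Brownian motion. We have shown that $y\mapsto\E[\Phi\mid B_t=y]$ has gradient at most $Ck^Cr^{3/2}(1-t)^{-1/2}$. So the martingale $\E[\Phi\mid B_t]$ has quadratic variation at most $Ck^Cr^3$ at time $1-e^{-k}$. By stability, its value at that time differs negligibly from $\Phi$. Thus $\Phi-\E\Phi\prec r^{3/2}$. As $\prob[\Phi=0]\ge r^{-A}/2$, the lemma follows.
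\end{proof}

\begin{lemma}\label{l.four}
Let $o$ be a vertex of the grid, and let $D$ be the union of the cells contained in $B(o,\lambda)$, where $r/20\le\lambda\le r/10$. Let $x_1,\dots,x_4\in D$ be the consecutive vertices of a square centred at $o$. The number $\ell$ of components of $f^{-1}(0)\cap D$ separating $\{x_1,x_2\}$ from $\{x_3,x_4\}$ in $D$ satisfies $\ell\prec r^{3/4}$.
\end{lemma}

\begin{proof}
Define $\ell'$ in the same way with $\{x_2,x_3\}$ and $\{x_4,x_1\}$. By a quarter turn, it has the law of $\ell$. The Taylor approximation and the theorems of Harnack and B\'ezout show that w.o.p. the nodal set has at most $q=C\log^4r$ components in each cell.

Suppose that $\prob[\ell\ge r^{3/4+\gamma}]\ge r^{-A}$ for some large $r$. By Lemma~\ref{l.hamming}, there are $g,g'$ obeying the bound $q$ such that $\ell(g),\ell'(g')\ge r^{3/4+\gamma}$ and $\mathrm{dist}(g,g')\le r^{3/2+\gamma}$. Call a cell bad if the two types differ or if it contains some $x_i$. Discard the $O(q)$ curves that meet a cell containing some $x_i$. After composing $g'$ with a homeomorphism preserving every cell, we may assume that the two nodal sets coincide in all the cells that are not bad.

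Take one remaining curve counted by $\ell(g)$ and one counted by $\ell'(g')$. They intersect, since otherwise the second would miss one side of the first, and could not separate both $x_1$ from $x_2$ and $x_3$ from $x_4$. Starting from a common point, they run together until they meet a bad cell. This must happen because they are distinct. Every such pair therefore shares a bad cell, so
\[
(r^{3/4+\gamma}-Cq)^2\le Cq^2r^{3/2+\gamma}.
\]
This is false for large $r$.
\end{proof}

We can now prove Theorem~\ref{t.cross}. For a Jordan domain $D$ containing the segment $[x,y]$, let $T_D(x,y)$ be the number of components of $f^{-1}(0)\cap D$ separating $x$ from $y$. These are the components that cross the segment an odd number of times, so $T_D$ can only increase when $D$ shrinks. In the setting of Lemma~\ref{l.four}, checking each way in which a curve can split four points gives
\begin{equation}\label{e.four}
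T_D(x_1,x_3)+T_D(x_2,x_4)\le\frac12\sum_{i\bmod4}T_D(x_i,x_{i+1})+\ell+\ell' .
\end{equation}
Put $\rho_j=2^{-j/2}r/1000$, $\lambda_0=r/10$ and $\lambda_{j+1}=\lambda_j-\rho_j-2$. We stop at the first $j=J$ with $\rho_J\le1$, so that all $\lambda_j\ge r/20$. Define
\[
\mathcal T_j=r^{-2}\iint e^{-|o|/r}\,T_{B(o,\lambda_j)}\big(o-\tfrac{\rho_j}2e_\theta,\,o+\tfrac{\rho_j}2e_\theta\big)\,do\,d\theta .
\]
Average \eqref{e.four} over all squares with diagonal $\rho_j$, using for each a grid with a vertex at its centre. Lemma~\ref{l.four} gives $\mathcal T_j\le e^{\rho_j/r}\mathcal T_{j+1}+E_j$ with $E_j\prec r^{3/4}$. By Jensen's formula, the number of zeros of $f$ on a unit segment has all its moments finite, so $\mathcal T_J\prec1$. Hence $\mathcal T_0\prec r^{3/4}$.

Finally, take a regular polygon of side $\rho_0$ lying within $r/10$ of the circle $|x|=3r/2$. Each arc counted by $K(r)$ crosses some side an odd number of times. So $K(r)$ is at most the sum over the sides $[x,y]$ of $T_{B((x+y)/2,\lambda_0)}(x,y)$. Averaging over the positions of the polygon gives $K(r)\le C\mathcal T_0$. \qed

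\section{Proof of Theorem \ref{t.main}}

\subsection{Curves of a given size}

Almost surely, $N(R,f)$ is the number of closed nodal curves in $B(0,R)$. Given a closed curve $\gamma$ and an angle $\vartheta$, let $z$ and $\rho$ be the centre and the half-diagonal of its bounding rectangle in the frame $(e_\vartheta,e_\vartheta^\perp)$. For nodal curves, the Faber--Krahn inequality gives $\rho>2$.

Choose a Lipschitz $\omega\ge0$ supported in $[1/2,2]$ with $\sum_{L=2,4,8,\dots}\omega(\rho/L)=1$ for $\rho\ge2$. Choose also a radial Lipschitz probability density $\varphi$ supported in the unit disc. Set
\[
F^\vartheta=\sum_\gamma\omega(\rho/L)\varphi(z/L),\qquad F=F_L=\frac1{2\pi}\int_0^{2\pi}F^\vartheta d\vartheta ,
\]
the sum being over closed nodal curves. The functional $F$ is unchanged when $f$ is rotated or multiplied by a non-zero constant. In particular, it has no odd chaos. It counts curves in $B(0,3L)$ of diameter at least $L/2$. So $F^\vartheta\le CL^2$ by Faber--Krahn, and $F^\vartheta\prec L^{3/4}$ by Theorem~\ref{t.cross}.

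Let $G_L$ be the projection of $F$ onto the chaoses of order at least $4$. Fix any $C_0$ and put
\[
v(G)=\sup_{1\le R\le L^{C_0}}R^{-2}\Big\|\int_{B(0,R)}G\circ\tau_x\,dx\Big\|_2^2 .
\]

\begin{lemma}\label{l.key}
We have $v(G_L)=O(L^{4-1/400})$.
\end{lemma}

The proof runs until the end of Section~\ref{s.sum}. By stability, $\|F-\Gamma(1-\tau)F\|_2\le L^C\tau^c$. We may therefore replace $G_L$ by $\Q F$, where $\Q$ projects onto the chaoses of order between $4$ and a large power of $L$. On these chaoses, a negligible change in $T$ produces a negligible change in $\Gamma(T)$.

Fix a small $\eps>0$, and let $b$ be the power of two nearest to $L^{\eps^2}$. We write $x\lessapprox y$ for $x=O(L^{C\eps}y)$, where $C$ does not depend on $\eps$. Let $\chi_\delta(\theta)=\chi(\theta/\delta)$, where $0\le\chi\le1$ is smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The response of $F$ to a beam of aperture $\delta$ is
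\[
X_\delta=\Gamma(\chi_\delta)F .
\]
Disjoint sectors of directions modulo $\pi$ carry independent parts of $f$. Rotation invariance and Bessel's inequality therefore give $\var X_\delta\le C\delta\|F\|_2^2$.

Next we decompose $X_\delta$ according to its transverse extent. Write its Hoeffding decomposition as a sum over finite sets $J\subset\Z$ of indices, and let $W_\delta$ be the power of two nearest to $b^2/\delta$. Let $X^0_\delta$ collect the terms for which $\min J$ and $\max J$ lie in equal or adjacent dyadic intervals of length $W_\delta$. Every other non-empty $J$ determines a unique pair of dyadic intervals $A\ni\min J$ and $B\ni\max J$, of a common length $W\ge W_\delta$, which are not adjacent but have adjacent parents. The terms attached to $(A,B)$ are selected by the orthogonal projection
\[
\mathcal D_{AB}=(1-\E_A)(1-\E_B)\,\E_{\Z\setminus\mathrm{hull}(A\cup B)},
\]
where $\E_I$ integrates out $\xi_I=(\xi_m)_{m\in I}$.

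From now on, $1/L\le\delta\le L^{-1/5}$. We apply this decomposition at the slightly larger aperture $\delta'=L^\eps\delta$, and write
\[
Y_{AB}=\mathcal D_{AB}X_{\delta'},\qquad n=\delta L,\qquad s=L/W .
\]
Note that $X_\delta=\Gamma(\chi_\delta)X_{\delta'}$. By \eqref{e.nsp} and stability, $F$ and $X_{\delta'}$ differ negligibly from functions of $\xi_{[-20L,20L]}$. So we keep only the pairs for which $A$ and $B$ both meet $[-20L,20L]$. There are $O(s)$ such pairs of length $W$, and $1/40\le s\lessapprox n$. The symbol $\sum_{AB}$ denotes the sum over these pairs, with $W$ fixed. By orthogonality,
\begin{equation}\label{e.bessel}
\sum_{AB}\|Y_{AB}\|_2^2\le\var X_{\delta'}\lessapprox nL^{1/2}.
\end{equation}

\subsection{Following a curve from strip to strip}

Call $w$ \emph{admissible} if $\max(b/\delta',10^3L\delta')\le w\le\min(L,W/10)$. This implies $w^2\ge bL$. Put $d=\lfloor w/(10^3L\delta')\rfloor$.

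Write $f=f_0+f_1+\dots+f_d$ with independent summands, where for $j\ge1$ the field $f_j$ is $2\,\mathrm{Re}\sum_m\xi_{j,m}u_m[\chi_{\delta'}]$ rotated by the angle $5(j-1)\delta'$. Let $\vartheta$ be uniform and independent. By rotation invariance,
\begin{equation}\label{e.copies}
\E[F^\vartheta\mid\xi_j]=X_{\delta'}(\xi_j)\qquad(1\le j\le d).
\end{equation}
By \eqref{e.nsp}, on $B(0,5L)$ the packet with coefficient $\xi_{j,m}$ is negligible wherever $|x_2-m|\ge w/2$. Cut it off smoothly to $|x_2-m|\le w$. The resulting field $\tilde f$ differs negligibly from $f$ in $C^1(B(0,5L))$, and its nodal set is almost surely non-singular. We orient its nodal curves by keeping positive values on the left.

A \emph{buffer} is an interval of indices $[c-3w,c+3w]$. Let $\sigma$ be a union of $|\sigma|$ disjoint buffers. The components $P$ of $\Z\setminus\sigma$ are the \emph{players}, and the private input of $P$ is $(\xi_{j,P})_{j\le d}$. The \emph{public} input $U$ consists of $\vartheta$, $f_0$ and all the $\xi_{j,\sigma}$. The player between buffers centred at $c<c'$ knows $\tilde f$ on $\{c-w\le x_2\le c'+w\}$, and $\tilde f$ is public on each strip $\{|x_2-c|\le w\}$. A \emph{passage} is a nodal arc in $B(0,5L)$ crossing such a strip. Covering its middle line by $O(L/w)$ small discs, we see from Theorem~\ref{t.cross} and stability that w.o.p. each buffer has at most
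\[
M=bLw^{-1/4}
\]
passages. The passages are labelled by a public rule.

Fix a subfamily $\sigma_0\subset\sigma$ of buffers. For each possible label $a$ of a passage of $\sigma_0$, and each integer $1\le t\le C\log L$, consider the following protocol.
\begin{itemize}
\item If $a$ is unused, or if some buffer of $\sigma$ has more than $M$ passages, nothing is said.
\item Otherwise the curve is followed from the end of passage $a$. The player whose region it has entered follows it to the end of the next passage. He announces the label of that passage and the bounding rectangle of the piece just followed, rounded outwards to the precision $e^{-\log^2L}$. The next player then takes over.
\item The protocol stops when the curve leaves $B(0,5L)$, returns to $a$, or has made $2^t$ passages of $\sigma_0$.
\end{itemize}
Let $\Pi^{a,t}$ be the transcript. Given $U$, each event $\{\Pi^{a,t}=\pi\}$ is a product of events concerning the individual players. This is the \emph{rectangle property}. A message has $O(\log^2L)$ bits, and each passage is reached from at most $2^t$ labels $a$. The conditional entropies therefore satisfy
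\begin{equation}\label{e.entropy}
\sum_aH(\Pi^{a,t}\mid U)\le C\,2^t|\sigma|M\log^2L .
\end{equation}

If the curve closes after exactly $\ell\in(2^{t-1},2^t]$ passages of $\sigma_0$, put $\Phi^{a,t}=\ell^{-1}\omega(\rho/L)\varphi(z/L)$, computed from the announced rectangles. Otherwise put $\Phi^{a,t}=0$. Then $0\le\Phi^{a,t}\le C2^{-t}$, and by stability
\begin{equation}\label{e.protocol}
F^\vartheta=F_{\rm loc}+\sum_{a,t}\Phi^{a,t}+\text{negligible}.
\end{equation}
Here $F_{\rm loc}$ accounts for the curves with no passage of $\sigma_0$. Each such curve lies in the region of some player of $\sigma_0$, and we assign it to the lowest one. Truncating each player's count at $L^3$, we see that $F_{\rm loc}$ is a sum of bounded terms, each depending only on $U$ and on one player of $\sigma_0$.

Our first use of the protocol is an $L^1$ estimate.

\begin{lemma}\label{l.L1}
If $ns\le L^{0.9}$, then $\sum_{AB}\|Y_{AB}\|_1\lessapprox L^{-1/4}ns^{13/8}$.
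\end{lemma}

\begin{proof}
After splitting the pairs into a bounded number of families, we may assume that their hulls are $W$-separated. The width $w=W/40$ is admissible. Let $\sigma=\sigma_0$ have one buffer inside each pair and one between consecutive pairs. Merge the players containing an interval $A$ into one player, and the others into a second player. Add to $U$ all the variables other than the $\xi_{j,A}$ and $\xi_{j,B}$. This preserves \eqref{e.entropy} and the rectangle property.

Enumerate the triples $(j,A,B)$ by an index $i$. Put $\alpha_i=\xi_{j,A}$, $\beta_i=\xi_{j,B}$ and
\[
g_i=(\mathcal D_{AB}\,\mathrm{sign}\,Y_{AB})(\xi_j),\qquad g=\sum_ig_i .
\]
Each $g_i$ is a function of $(U,\alpha_i,\beta_i)$, is bounded by $4$, and has mean zero in $\alpha_i$ and in $\beta_i$ separately. For $\Pi=\Pi^{a,t}$, we claim that
\begin{equation}\label{e.sdpi}
\|\E[g\mid\Pi,U]\|_2^2\le CH(\Pi\mid U).
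\end{equation}
As in \cite{HLPS}, we reveal the two inputs in opposite orders. Let $S_i$ be the conditional expectation given $(\Pi,U,\alpha_{\le i},\beta)$, and $S_i'$ that given $(\Pi,U,\alpha,\beta_{\ge i})$. These projections commute, since $\alpha$ and $\beta$ are independent given $(\Pi,U)$. The projections $\Delta_i=(S_i-S_{i-1})(S'_i-S'_{i+1})$ are orthogonal to each other and to $\E[\,\cdot\mid\Pi,U]$. Moreover, $\Delta_ig=(1-S_{i-1})(1-S'_{i+1})g_i$. As the $g_i$ are orthogonal,
\[
\|\E[g\mid\Pi,U]\|_2^2\le\sum_i\big(\|g_i\|_2^2-\|\Delta_ig\|_2^2\big)\le\sum_i\big(\|S_{i-1}g_i\|_2^2+\|S'_{i+1}g_i\|_2^2\big).
\]
Pinsker's inequality bounds $\|S_{i-1}g_i\|_2^2$ by a constant times the mutual information $I(\Pi;\alpha_i\mid U,\alpha_{<i})$. These informations sum to at most $H(\Pi\mid U)$. The other term is symmetric, which proves \eqref{e.sdpi}.

By \eqref{e.copies}, $\E[F^\vartheta g]=d\sum_{AB}\|Y_{AB}\|_1$. Also $\E[F_{\rm loc}g]=0$, and $\sum_a\|\Phi^{a,t}\|_2^2\le C2^{-t}(\E F+1)$. Combining \eqref{e.protocol}, Cauchy--Schwarz, \eqref{e.sdpi} and \eqref{e.entropy}, we get
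\[
d\sum_{AB}\|Y_{AB}\|_1\lessapprox\sum_t(2^{-t}L^{3/4})^{1/2}(2^tsM)^{1/2}\lessapprox L^{3/4}s^{5/8}.
\]
Since $1/d\lessapprox ns/L$, the lemma follows.
\end{proof}

To pass from $L^1$ to $L^2$, we need pointwise information. Fix a pair $(A,B)$ and an admissible $w$, and let $\sigma_0$ be a single buffer in the middle of the gap between $A$ and $B$.

We build a forest of intervals, called \emph{nodes}. Its roots are the two components of $[-30L,30L]\setminus\sigma_0$. Each node longer than $b^2w$ is split by $b-1$ new buffers into $b$ nearly equal children. Let $\sigma_P$ be the union of $\sigma_0$ and of the buffers that split the strict ancestors of $P$. The depth is $O(\eps^{-2})$, so $\sigma_P$ has at most $b^2$ buffers. The children $c$ of $P$ share the same set $\sigma_c$, which we call $\sigma'_P$.

\begin{lemma}\label{l.tree}
There are functions $\eta_P$ of $\xi_{P\cup\sigma_P}$ and $\eta'_P$ of $\xi_{\sigma'_P}$, with values in $[0,L^C]$, such that
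\[
|Y_{AB}|\le C\sum_{P\text{ root}}\eta_P+\text{negligible},\qquad
\eta_P\le C\Big(\eta'_P+\sum_{c\text{ child of }P}\eta_c\Big)\quad(P\text{ not a leaf}),
\]
and $\E\eta_P,\ \E\eta'_P\lessapprox\beta(w):=nLw^{-5/4}$.
\end{lemma}

\begin{proof}
Fix $j,a,t$ and a system $\sigma\supset\sigma_0$. Let $p$ be the law of $\Pi^{a,t}$ given $U$, and $p_I$ its law given $(U,\xi_{j,I})$. Put $h_I^2=\sum_\pi(\sqrt{p_I}-\sqrt p)^2$. The squared Hellinger distance is at most the relative entropy, and the $\xi_{j,I}$ are independent given $U$. Hence
\begin{equation}\label{e.mean}
\sum_{j\le d}\E h_I^2\le\sum_{j\le d}I(\Pi^{a,t};\xi_{j,I}\mid U)\le H(\Pi^{a,t}\mid U).
\end{equation}
If $I$ is a union of players, the rectangle property gives $p_I=p\prod_{c\subset I}(p_c/p)$. This has two consequences.

First, for two players $c,c'$, the signed measure $p_{c\cup c'}-p_c-p_{c'}+p=p\,(p_c/p-1)(p_{c'}/p-1)$ has total mass zero. To bound its negative part, use $(x^2-1)(1-y^2)\le4(x-1)^2+4(1-y)^2$ for $x\ge1\ge y\ge0$. We obtain
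\begin{equation}\label{e.two}
\sum_\pi|p_{c\cup c'}-p_c-p_{c'}+p|\le8(h_c^2+h_{c'}^2).
\end{equation}
Second, if $I$ is a union of $b$ players, we have Jayram's inequality \cite{Ja}:
\begin{equation}\label{e.jayram}
h_I^2\le4\sum_{c\subset I}h_c^2 .
\end{equation}
Indeed, $h_{c\cup c'}=\|\sqrt{p_c}-\sqrt{p_{c'}}\|_2$, so for $k$ players $\sum_{c<c'}h^2_{c\cup c'}\le k\sum_ch_c^2$. Merging the players along a suitable perfect matching thus multiplies $\sum h_c^2$ by at most $k/(k-1)$. The product of these factors over $k=2,4,8,\dots$ is less than $4$.

For a quantity $Z$ depending on $j,a,t$, write
\[
\langle Z\rangle(\xi)=\frac1d\sum_{j,a,t}2^{-t}\,\E[Z\mid\xi_j=\xi].
\]
Using the protocols with $\sigma=\sigma_P$, set $\eta_P=\langle h_P^2\rangle$ and $\eta'_P=\langle h^2_{\sigma'_P\setminus\sigma_P}\rangle$. They depend on the stated variables. By \eqref{e.mean} and \eqref{e.entropy}, their means are $\lessapprox M/d\lessapprox\beta(w)$.

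To bound $h_P$, reveal first $\xi_j$ on the new buffers, and then on the children. The first step produces $\eta'_P$. In the second step, convexity allows us to make the new buffers public for all $j$. We may then replace the transcript by the one for $\sigma'_P$, which determines it unless a new buffer has more than $M$ passages. This exception is public and negligible, and we add its contribution to $\eta_P'$. Now \eqref{e.jayram} gives the second inequality of the lemma.

Finally, let $P_1,P_2$ be the roots. The operator $(1-\E_{P_1})(1-\E_{P_2})$ kills the contribution of $F_{\rm loc}$ to \eqref{e.copies}. So \eqref{e.protocol} and \eqref{e.two}, averaged over $j$, give
\[
|(1-\E_{P_1})(1-\E_{P_2})X_{\delta'}|\le C(\eta_{P_1}+\eta_{P_2})+\text{negligible}.
\]
Up to a negligible error, $Y_{AB}$ is the image under $\mathcal D_{AB}$ of the function on the left. Now $\mathcal D_{AB}$ is a signed sum of four conditional expectations. Replacing each $\eta_P$ and $\eta_P'$ by the sum of these four conditional expectations completes the proof.
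\end{proof}

\subsection{Large values}

Choose a trigonometric polynomial $\tilde\chi$ of degree at most $b/\delta$, with $|\tilde\chi|\le1$ and $\tilde\chi-\chi_\delta$ negligible. Then $\Gamma(\tilde\chi)$ maps functions of $\xi_I$ to functions of $\xi_{I^+}$, where $I^+$ is the $(b/\delta)$-neighbourhood of $I$. Moreover,
\begin{equation}\label{e.thin}
\|1_I\tilde\chi\|^2\le C\delta\,\#I .
\end{equation}
Put $\psi=\psi_{AB}=|\Gamma(\tilde\chi)Y_{AB}|$, $\psi_P=\Gamma(\tilde\chi)\eta_P$ and $\psi'_P=\Gamma(\tilde\chi)\eta'_P$. These functions inherit the inequalities and the means of Lemma~\ref{l.tree}.

\begin{lemma}\label{l.sup}
We have $\psi\lessapprox L^{-1/4}n^{9/4}$ w.o.p.
\end{lemma}

\begin{proof}
If $n\ge L^{4/9}$, this follows from $F\prec L^{3/4}$. Otherwise $w=b/\delta'$ is admissible, and $\beta:=\beta(w)\lessapprox L^{-1/4}n^{9/4}$. If $\#I\le Cb^2w$, the right side of \eqref{e.thin} is at most $L^{-\eps/2}$. Hypercontractivity then gives
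\begin{equation}\label{e.flat}
\Gamma(\tilde\chi)g\prec\E g+L^{-1}\quad\text{for every function $0\le g\le L^C$ of $\xi_I$.}
\end{equation}
This applies to all the $\eta'_P$, and to $\eta_P$ when $P$ is a leaf. A node of length at most $b^6/\delta$ has $\lessapprox1$ descendants, so for such a node $\psi_P\prec L^{C\eps}\beta$.

Let $P$ be longer, and suppose that its children satisfy $\psi_c\prec T$. Since $\sigma_c$ has at most $b^2$ buffers, we can write $c\cup\sigma_c=I_1\cup I_2$, where $I_1$ lies within $b^4/\delta$ of $c$, $I_2\subset\sigma_c$, and $I_1^+\cap I_2^+=\emptyset$. The operator $\Gamma(\tilde\chi)$ acts independently on these two groups of variables. Freezing $\xi_{I_1^+}$ and applying \eqref{e.flat} to $I_2$, we get
\[
\psi_c\prec\bar\psi_c+L^{-1},\qquad\text{where }\bar\psi_c=\E[\psi_c\mid\xi_{I_1^+}]\prec T .
\]
The $\bar\psi_c$ of even rank are independent, and so are those of odd rank. Bernstein's inequality gives $\sum_c\bar\psi_c\prec T+\sum_c\E\psi_c$, and hence $\psi_P\prec T+L^{C\eps}\beta$. As the depth is bounded, induction proves the lemma.
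\end{proof}

This bound is not quite sufficient. We also need to know that a large value seldom persists as one moves along the beam. For integers $t$, put
\[
\xi^{(t)}=\chi_{2\delta}e^{it\cos\theta}\xi+\zeta_t ,
\]
where the $\zeta_t$ are independent Gaussians with covariance $1-\chi_{2\delta}^2$. Each $\xi^{(t)}$ has the law of $\xi$.

\begin{lemma}\label{l.times}
Let $w\ge b^2/\delta$ be admissible, $D\le L^3$ and $1\le T\le L^C$. Then w.o.p.
\[
\#\{1\le t\le D:\ \psi(\xi^{(t)})>T\}\lessapprox w^2+D(\beta(w)/T)^{1/3}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of these \emph{bad times}, and put $T_k=T(\log L)^{-3(k+1)}$. To a node $P$ of depth $k$ we attach the event $E_P$ and, unless $P$ is a leaf, the event $E_P'$:
\[
E_P=\{\psi_P>T_k\},\qquad E'_P=\Big\{\psi'_P+\sum_c\E[\psi_c\mid\xi_{(\sigma'_P)^+}]>T_{k+1}\Big\}.
\]
By Markov's inequality, they have probability at most $q=L^{C\eps}\beta(w)/T$. We may assume $q\le1$.

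Given $\xi_{(\sigma'_P)^+}$, the $\psi_c$ are independent. Bernstein's inequality, applied to the $\min(\psi_c,T_{k+1})$, shows that w.o.p. $E_P$ implies $E'_P$ or one of the $E_c$. So w.o.p. every bad time $t$ has a descending chain of nodes, starting from a root, along which $\xi^{(t)}\in E_P$. The chain ends at a leaf or at a node for which $\xi^{(t)}\in E'_P$. Choose an integer $x(t)$ in its last node.

\emph{Selecting a tube.} A tube consists of an integer interval $J\subset[1,D]$, an affine function $y(t)$ whose graph contains two integer points of $[0,D]\times[-30L,30L]$, and an integer $h\in[b|J|^{1/2},L^2]$. Its mass is the number of bad $t\in J$ with $|x(t)-y(t)|\le h$. There are $L^{O(1)}$ tubes.

Take a tube maximising the mass divided by $(h|J|)^\eps$, and let $\mu$ be its mass. Then $\mu\ge L^{-5\eps}\#\mathcal B$. We may assume $\#\mathcal B\ge L^{7\eps}w^2$, so that $|J|\ge\mu\ge L^{2\eps}w^2$.

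Fix an integer $p$, and then a small constant $\lambda=\lambda(p,\eps)$. Call the tube \emph{wide} if $\lambda h\ge b|J|^{1/2}$. By maximality, a subinterval of length $2\lambda|J|$ carries mass $O(\lambda^\eps\mu)$. In the wide case, so does every tube over $J$ of half-width $\lceil\lambda h\rceil$. Hence at least $\mu^p/2$ of the $p$-tuples of points $(t_k,x_k)$, $x_k=x(t_k)$, in our tube are \emph{spread}, in the following sense:
\begin{itemize}
\item the times $t_k$ are $\lambda|J|$-separated;
\item if the tube is wide, no point is within vertical distance $\lambda h$ of the line through two others.
\end{itemize}

To each bad time in the tube we attach a \emph{witness}. It is $E_P$ for the first node $P$ of the chain of length at most $h/b^3$. If there is no such node, the last node $P$ is not a leaf, and the witness is $E'_P$. Given the tube and $t$, there are only $O(b^4)$ possible witnesses.

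\emph{Spread witnesses are weakly dependent.} Fix a tube, times $t_1,\dots,t_p$, and possible witnesses whose nodes contain points $x_k$ forming a spread tuple. We claim that they all occur with probability at most $(2q^{1/3})^p$.

The $k$th witness depends on $\xi^{(t_k)}$ on a set of $O(b^2w)$ indices near the buffers, and possibly on an interval $I_k\ni x_k$ of length at most $h/b^3$. The first set has at most $|J|^{1/2}/b$ elements, and so does $I_k$ if the tube is not wide. By \eqref{e.vdc}, sets of this size at $\lambda|J|$-separated times have cross-covariances of norm $O(1/b)$. The sum of the corresponding projections is therefore at most $1+O(1/b)$.

It remains to treat the intervals $I_k$ in a wide tube. Put $\rho=\lambda h/(3|J|)$ and $r_{kl}=(x_k-x_l)/(t_k-t_l)$. Let $0\le\chi_{kl}=\chi_{lk}\le1$ be a smooth cut-off supported in $|\sin\theta-r_{kl}|\le\rho$ and equal to $1$ on $|\sin\theta-r_{kl}|\le\rho/2$. For fixed $k$, the slopes $r_{kl}$ are $3\rho$-separated, so $\sum_l\chi_{kl}\le1$. By \eqref{e.nsp}, the covariance between $\xi^{(t_k)}_{I_k}$ and $\xi^{(t_l)}_{I_l}$ changes negligibly when its symbol is multiplied by $\chi_{kl}$. So, for vectors $a_k\in\ell^2(I_k)$, the off-diagonal part of the Gram form is at most
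\[
\sum_{k\ne l}\int\chi_{kl}|a_k||a_l|\frac{d\theta}{2\pi}\le\sum_k\int\Big(\sum_l\chi_{kl}\Big)|a_k|^2\frac{d\theta}{2\pi}\le\sum_k\|a_k\|^2 ,
\]
up to a negligible error. These projections thus sum to at most $2+O(1/b)$. The claim follows from \eqref{e.bl} with $\Lambda=3+O(1/b)$.

In a fixed tube, the expected number of spread tuples of times and witnesses that all occur is therefore at most $(CDb^4q^{1/3})^p$. Markov's inequality and a union bound over tubes give $\mu\le CL^\eps Db^4q^{1/3}$, except with probability $L^{O(1)-\eps p}$. Since $p$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{l.key}}\label{s.sum}

A chaos kernel is a function of directions $\theta_1,\dots,\theta_q$. Define their \emph{aperture} as the length of the shortest arc modulo $\pi$ containing them.

Take $O(1/\delta)$ boundedly overlapping $\pi$-periodic bump functions $0\le\chi_S\le1$, each supported in an arc of length $\delta/4$ modulo $\pi$, such that every arc of length $\delta/20$ lies in some $\{\chi_S=1\}$. The operator $\M_\delta=\prod_S(1-\Gamma(\chi_S))$ multiplies kernels by a function with values in $[0,1]$. This function equals $1$ for apertures above $\delta/4$ and $0$ for apertures below $\delta/20$. On centred variables, $\M_\delta^2$ is a combination, with bounded coefficients, of $O(1/\delta)$ operators $\Gamma(\chi)$ with $\chi$ smooth at scale $\delta$.

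The squared norm defining $v$ is a weighted $L^2$ norm of the kernels, with a rotation-invariant weight. Sort the kernels by aperture, and cover the circle by $O(1/\delta)$ rotations of $[-\delta,\delta]$. With $\delta$ running over the numbers $2^j/L$ up to $\delta_*\asymp L^{-1/5}$, we get
\begin{equation}\label{e.split}
v(\Q F)\le v(\Q\M_{\delta_*}F)+CL\,v(\Q X_{1/L})+C\sum_\delta\delta^{-1}v(\Q\M_\delta X_\delta).
\end{equation}

\emph{Step 1: correlations travel along tubes.} Let $Y$ be a polynomially bounded function of $\xi_I$, where $I$ is an interval of length $O(W)$ and $W\ge1/\delta$. Let $\chi$ be smooth at scale $\delta$, and let $|x|\le2L^{C_0}$. By \eqref{e.nsp}, the operator $1_I\chi e^{ix\cdot e_\theta}1_I$ changes negligibly when $\chi$ is cut off smoothly to the set
\[
\Theta_x=\{\theta:\ |x\cdot e_\theta^\perp|\le2b\max(W,|x|^{1/2})\}.
\]
So does $\langle\Q Y,\Gamma(\chi e^{ix\cdot e_\theta})Y\rangle$. If $|x|\ge b^3W/\delta$, then $\Theta_x$ is an arc modulo $\pi$ of length less than $\delta/20$, and $\M_\delta$ kills the kernels supported on it. We draw three conclusions.

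(a) The covariance of $\Q\M_{\delta_*}F$ with its translate by $x$ is negligible unless $|x|\lessapprox L/\delta_*$. Hence $v(\Q\M_{\delta_*}F)\lessapprox(L/\delta_*)^2L^{3/2}\lessapprox L^{3.9}$.

(b) Let $Z=\Q X_{1/L}=\Q\Gamma(\chi_{2/L})X_{1/L}$, for which we may take $W=bL$. Its covariance is negligible unless $|x_2|\lessapprox L+|x_1|/L$. In that region it is $\lessapprox\min(1,L^4|x|^{-2})\|Z\|_2^2$, by \eqref{e.vdc} and because the chaoses have order at least $4$. Integrating gives, up to a negligible error,
\begin{equation}\label{e.last}
L\,v(\Q X_{1/L})\lessapprox L^4\|\Q X_{1/L}\|_2^2 .
\end{equation}

(c) The covariance of $Z=\Q\M_\delta\Gamma(\chi_\delta)Y$ is negligible unless $|x_1|\lessapprox W/\delta$ and $|x_2|\lessapprox W$. Hence, up to a negligible error,
\begin{equation}\label{e.tube}
v(Z)\lessapprox W^2\delta^{-1}\|Z\|_2^2 .
\end{equation}
This remains true for $W_{\delta'}\le W\le1/\delta$, since $1/\delta\lessapprox W_{\delta'}$.

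\emph{Step 2: the terms $Y_{AB}$.} Write $n=L^\nu$ and $s=L^\mu$, and put
\[
e_1=\tfrac54\nu+\tfrac58\mu-\tfrac12,\qquad e_2=\tfrac12-\nu-\mu,\qquad e=\min(e_1,e_2),\qquad c=\tfrac1{300}.
\]
We have
\begin{equation}\label{e.L2}
\sum_{AB}\|\psi_{AB}\|_2^2\lessapprox n^2s\,L^e .
\end{equation}
Indeed, \eqref{e.bessel} gives this with $e_2$. Lemmas~\ref{l.L1} and~\ref{l.sup} give it with $e_1$ when $ns\le L^{0.9}$, and otherwise $e=e_2$.

Let $Z_{AB}=\Q\M_\delta\Gamma(\chi_\delta)Y_{AB}$. We claim that
\begin{equation}\label{e.wide}
\delta^{-1}v\Big(\sum_{AB}Z_{AB}\Big)\lessapprox L^{4-c}.
\end{equation}
The left side is at most $Cs\delta^{-1}\sum_{AB}v(Z_{AB})$, and $sW^2\delta^{-2}=L^4/(n^2s)$. If $e\le-c$, the claim thus follows from \eqref{e.tube} and \eqref{e.L2}.

Suppose now that $e>-c$. Put
\[
D=\lceil W/\delta\rceil,\qquad\phi=L^{-e-c},\qquad w=(\phi D)^{1/2},\qquad T=L^{1/4-c}ns^{-5/8}.
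\]
The identity $\nu-\mu=\frac{16}5e_1+3e_2+\frac1{10}$ shows that $w\delta$ and $W/w$ both exceed $L^{0.03}$. The inequality $\nu+\mu+e\le\frac12$ gives $w\ge L^{0.74}$ and $n\le L^{0.51}$. So Lemma~\ref{l.times} applies. The exponent of $\phi^{-3}\beta(w)/T$ is
\[
\tfrac58\nu+\tfrac54\mu+\tfrac{29}8e+\tfrac{37}8c-\tfrac12 .
\]
Since $\frac{29}8e\le\frac43e_1+\frac{55}{24}e_2$, this exponent is at most $-\frac1{48}-\frac5{24}\mu+\frac{37}8c$, which is negative for large $L$. Consequently, w.o.p. there are $\lessapprox\phi D$ bad times.

Separating the bad times from the others and using Cauchy--Schwarz, we find, for every set $S\subset\{1,\dots,D\}$,
\[
\Big\|\sum_{t\in S}\psi(\xi^{(t)})\Big\|_2^2\lessapprox\#S\cdot D\,\big(T\|\psi\|_1+\phi\|\psi\|_2^2\big)+\text{negligible}.
\]
Now $\chi_{2\delta}\tilde\chi-\chi_\delta$ is negligible, and $\Q\M_\delta$ is a contraction commuting with translations. By Jensen's inequality, the same bound therefore holds for $\sum_{t\in S}Z_{AB}\circ\tau_{(t,0)}$.

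Tile the plane by rectangles of size $D\times W$. By (c), the integral of $Z_{AB}\circ\tau_x$ over the part of $B(0,R)$ in one rectangle is correlated with $\lessapprox1$ of the others, up to negligible errors. We thus improve \eqref{e.tube} to
\[
v(Z_{AB})\lessapprox W^2\delta^{-1}\big(T\|\psi_{AB}\|_1+\phi\|\psi_{AB}\|_2^2\big)+\text{negligible}.
\]
By Lemma~\ref{l.L1} and \eqref{e.L2}, the brackets sum to $\lessapprox n^2sL^{-c}$. This proves \eqref{e.wide}.

\emph{Step 3: the terms $X^0$.} Put $a(\delta)=(\delta L)^{-3}\|\Q X_\delta^0\|_2^2$. We claim that
\begin{equation}\label{e.narrow}
a(\delta)\lessapprox L^{-1/62}\qquad(1/L\le\delta\le L^{\eps-1/5}).
\end{equation}
If $\delta L\ge L^{1/3}$, this follows from $\var X_\delta\le C\delta\|F\|_2^2$. Otherwise, write $\Q X_\delta$ as $\Q\Gamma(\tilde\chi)X_{\delta'}$ up to a negligible error. The operator $\Gamma(\tilde\chi)$ moves each index by at most $b/\delta$. So only $X^0_{\delta'}$ and the $Y_{AB}$ with $W\le3W_\delta$ contribute to $X_\delta^0$.

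For these $Y_{AB}$ we have $\mu=\nu+O(\eps)$, and therefore
\[
e\le\min\big(\tfrac{15}8\nu-\tfrac12,\ \tfrac12-2\nu\big)+O(\eps)\le-\tfrac1{62}+O(\eps).
\]
Each of their images is orthogonal to all but $\lessapprox1$ of the others. By \eqref{e.L2}, they contribute $\lessapprox L^{-1/62}$ to $a(\delta)$.

Split $\Q X^0_{\delta'}$ into orthogonal blocks according to the dyadic interval of length $W_{\delta'}$ containing $\min J$. Each block depends on $2W_{\delta'}$ indices and lies in chaoses of order at least $4$. By \eqref{e.thin}, $\Gamma(\tilde\chi)$ multiplies its squared norm by at most $(Cb^2L^{-\eps})^4$. Each image is orthogonal to all but $O(L^\eps)$ of the others. Altogether,
\[
a(\delta)\le Cb^8a(\delta')+O(L^{C\eps-1/62}).
\]
At most $1/\eps$ iterations are needed, and $b^{8/\eps}\lessapprox1$. This proves \eqref{e.narrow}.

Up to a negligible error there are $\lessapprox n$ blocks. Applying \eqref{e.tube} to each of them gives
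\[
\delta^{-1}v\big(\Q\M_\delta\Gamma(\chi_\delta)X^0_{\delta'}\big)\lessapprox n\delta^{-4}\|\Q X^0_{\delta'}\|_2^2+1\lessapprox L^{4-1/62}.
\]
Together with \eqref{e.wide}, summed over the $O(\log L)$ values of $W$, this bounds the sum in \eqref{e.split}. Finally, $\Q X_{1/L}$ and $\Q X^0_{1/L}$ differ negligibly, so \eqref{e.narrow} bounds \eqref{e.last}. With (a), we conclude that $v(\Q F)\lessapprox L^{4-1/300}$. Taking $\eps$ small proves Lemma~\ref{l.key}. \qed

\subsection{Summing over the sizes}

We now deduce Theorem~\ref{t.main}. By the choice of $\omega$ and $\varphi$,
\[
N(R,f)=\sum_{L\le4R}\Big(L^{-2}\int_{B(0,R)}F_L\circ\tau_x\,dx+E_L\Big),\qquad|E_L|\le L^{-2}\int_{||x|-R|\le3L}F_L\circ\tau_x\,dx .
\]
Since $\|F_L\|_2\le CL^{4/5}$, we have $\sum_L\|E_L\|_2=O(R)$.

In polar coordinates, write $f=\sum_ma_mJ_{|m|}(|x|)e^{im\arg x}$ with $a_{-m}=\bar a_m$, and let $f_{\le r}$ be the sum over $|m|\le r$. By stability, uniformly in $L$,
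\begin{equation}\label{e.local}
\|F_L(f)-F_L(f_{\le r})\|_2\le C_Ar^{-A}\qquad(r\ge20L).
\end{equation}

\emph{The second chaos.} By rotation invariance, the second chaos of $F_L$ is $\sum p_m(|a_m|^2-1)$, with $p_m=p_{-m}$ and $\sum p_m^2\le CL^{8/5}$. By \eqref{e.local}, $p_m$ decays rapidly beyond $20L$. The variable $F_L(f_{\le r})$ is homogeneous of degree zero, so it is independent of $\sum_{|m|\le r}|a_m|^2$. Letting $r\to\infty$ gives $\sum p_m=0$.

The kernel $p(u)=\sum p_me^{imu}$ at the frequencies $(e_\theta,-e_{\theta+u})$ thus satisfies $|p(u)|\le CL^{13/10}\min(1,L^2u^2)$. We also have $|\widehat{1_{B(0,R)}}(y)|^2\le CR|y|^{-3}$. So the second chaos of $L^{-2}\int_{B(0,R)}F_L\circ\tau_x\,dx$ has variance at most
\[
CRL^{-4}\int_{-\pi}^{\pi}|u|^{-3}|p(u)|^2du\le CRL^{3/5}.
\]
Its sum over $L\le4R$ has norm $O(R^{4/5})$.

\emph{The higher chaoses.} There is an absolute constant $C_1$ such that, for $|x|\ge1$,
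\begin{equation}\label{e.cov}
\E[G_L\cdot G_L\circ\tau_x]=|x|^{-2}\sum_{|k|\le2}c_ke^{2ik|x|}+O(L^{C_1}|x|^{-3}),\qquad c_k=O(L^{C_1}).
\end{equation}
Indeed, by \eqref{e.local} the kernel of the fourth chaos is smooth on $(S^1)^4$, with derivatives polynomially bounded in $L$. Stationary phase in the four variables gives the main term, with coefficients independent of the direction of $x$ by isotropy. For the chaoses of order at least $6$, use \eqref{e.local} to write them as a sum over $r=20\cdot2^jL$ of functions of $(a_m)_{|m|\le r}$, with norms $O(L^Cr^{-10})$. The cross-covariance between $(a_m)_{|m|\le r}$ and the translate of $(a_m)_{|m|\le r'}$ has entries of modulus $|J_{m-m'}(|x|)|$ and norm at most $1$. Its norm is therefore $O((r+r')|x|^{-1/2})$. It enters with at least the sixth power, which gives the error term.

Integrate the covariance against $R^{-2}$ times the area of $B(0,R)\cap B(x,R)$, which is a fixed Lipschitz function of $|x|/R$. The oscillating terms in \eqref{e.cov} give convergent integrals, and we obtain constants $\kappa_L,\kappa_L'$ such that
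\[
\mathcal V_L(R):=R^{-2}\Big\|\int_{B(0,R)}G_L\circ\tau_x\,dx\Big\|_2^2=\kappa_L\log R+\kappa'_L+O(L^{C_1}R^{-1/2}).
\]
Apply Lemma~\ref{l.key} with $C_0=4C_1$. The two values $R=L^{2C_1}$ and $R=L^{4C_1}$ show that $\kappa_L$ and $\kappa'_L$ are $O(L^{4-1/400})$. Hence, for all $L$ and all $R\ge2$,
\[
\mathcal V_L(R)\le CL^{4-1/400}\log R .
\]

It follows that, for each fixed $L_0$, the variable $N(R,f)-\E N(R,f)$ differs from
\[
\int_{B(0,R)}\sum_{L\le L_0}L^{-2}G_L\circ\tau_x\,dx
\]
by at most $CL_0^{-1/800}R\sqrt{\log R}+CR$ in $L^2$. The expansion \eqref{e.cov} also holds for the finite sum $\sum_{L\le L_0}L^{-2}G_L$, so the variance of this integral, divided by $R^2\log R$, converges as $R\to\infty$. Letting $L_0\to\infty$, we conclude that $\var N(R,f)/(R^2\log R)$ has a finite limit. \qed

\end{document}
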